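\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\SB}{{\mathcal{B}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\SH}{{\mathcal{H}}}
\newcommand{\SU}{{\mathcal{U}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\ch}{\mathfrak{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{h--principle for Strong Symplectic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D05, 57R30. Secondary: 53D17, 57R65.}
\keywords{symplectic foliations, Poisson structures, h--principle.}

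\begin{abstract}
We prove that strong symplectic foliations of codimension one satisfy the existence h--principle on every closed manifold of dimension at least five. The calibrating 2--form can be chosen in any cohomology class, including zero. In particular, all odd--dimensional spheres of dimension at least five carry such foliations.
\end{abstract}
\maketitle

This article determines which closed manifolds of dimension at least five carry a strong symplectic foliation. A codimension--1 foliation is \emph{symplectic} if its leaves are endowed with a smoothly varying symplectic form; this is the same as a regular Poisson structure of corank one. It is \emph{strong} if the leafwise form is the restriction of a closed 2--form on the ambient manifold, and \emph{exact} if that 2--form can be taken exact.\\

R. Casals, \'A. del Pino and F. Presas \cite{CPP} proposed to look for the border between flexibility and rigidity for contact foliations and for strong symplectic foliations. They proved an existence h--principle for the former in dimension four, which was extended to all dimensions in \cite{BEM}. The latter have been expected to be rigid. In dimension three they are the taut foliations, and Novikov's theorem excludes them from $\S^3$. In higher dimensions they support approximately holomorphic geometry \cite{IM} and pseudoholomorphic curves, and they were put forward in \cite{MT} as the right analogue of taut foliations. The article \cite{GNT} obstructs certain symplectic foliations from being strong, and S. Venugopalan \cite{Ve} conjectured that no closed simply connected manifold carries a strong one.\\

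Even without the strong condition, the existence results in the literature for closed manifolds consist of families of examples. Y. Mitsumatsu \cite{Mi} made Lawson's foliation of $\S^5$ symplectic and pointed out that the case of higher spheres was open. His foliation has a compact leaf and thus is not strong. Further 5--dimensional examples appear in \cite{Mor,GT}. The general existence theorems of \cite{FF} and \cite{GT} concern, respectively, open manifolds and conformal symplectic leaves.\\

All foliations and Haefliger structures below are smooth, cooriented and of codimension one. An almost contact structure is a cooriented hyperplane field with a linear symplectic structure. The tangent distribution of a symplectic foliation is one. Our main result says that there is no other obstruction:

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$, with an almost contact structure $\xi$ and a Haefliger structure $\SH$. There exist a foliation $\SF$ and a 1--form $\lambda$ on $M$ such that $d\lambda$ is symplectic on every leaf, $(T\SF,d\lambda)$ is homotopic to $\xi$, and $\SF$ is homotopic to $\SH$ as a Haefliger structure.
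\end{theorem}

\begin{corollary}\label{cor:class}
A closed connected manifold $M$ of dimension at least five admits a strong symplectic foliation if and only if it is almost contact. In that case the closed 2--form can be chosen in any class of $H^2(M;\R)$.
\end{corollary}

\begin{corollary}\label{cor:spheres}
Every homotopy sphere of odd dimension at least five admits an exact, hence strong, symplectic foliation.
\end{corollary}

Thus the conjecture in \cite{Ve} fails in every odd dimension greater than three, and the strong condition puts no restriction on the topology of the manifold.

\begin{remark}
Theorem \ref{thm:main} is an existence statement. We make no claim about families, or about extending a structure given on part of $M$.
\end{remark}

The proof goes two dimensions up and comes back. We first embed $M$ in a manifold $N^{2n+3}$ with an exact symplectic foliation and concave boundary, using the h--principles of \cite{Me,BEM,EM,BM}. The volume which enters through the boundary is absorbed by a piece modelled on Hirsch's foliation \cite{Hi}. We then construct a Donaldson hypersurface $X\subset N$ that avoids the boundary. It is closed, it carries an exact symplectic foliation, and it differs from $M$ by surgeries on $n$--spheres. Finally, we show that these spheres can be chosen Lagrangian in the leaves of $X$, so that the surgeries are performed by Dehn twists.\\

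The second step adapts \cite{Do,IM}, and uses limit holomorphic sections as in \cite{Mo}. Surgery by Dehn twists in a leaf is due to D. Mart\'inez Torres \cite{MT}. The way we use vanishing lattices follows \cite{Be}, and the bordism argument parallels the use of Kreck's surgery \cite{Kr} in contact topology \cite{BCS}.\\

Section \ref{sec:intro} collects the elementary operations. Section \ref{sec:hprin} states the h--principles that we quote and constructs $N$. Section \ref{sec:local} constructs $X$ and describes its local topology, and Section \ref{sec:spheres} produces the Lagrangian spheres. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}.

\section{Foliated Symplectic Topology}\label{sec:intro}

Throughout, $n\geq2$ and $m=n+1$. Foliations are transverse to the boundary. A foliation is \emph{minimal} if all its leaves are dense. Every leafwise 1--form extends to an ambient one, so an exact symplectic foliation amounts to a leafwise 1--form with non--degenerate leafwise differential.

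\subsection{Liouville foliations}\label{ssec:liouville}

\begin{definition}
A Liouville foliation is a compact manifold with an exact symplectic foliation $(\SF,\lambda)$ whose leafwise Liouville field is transverse to the boundary. A boundary component is convex if this field points outwards, and concave otherwise.
\end{definition}

The boundary is a contact foliation in the sense of \cite{CPP}. We write $(Y,\xi)\times\S^1$ for the contact foliation with leaves $(Y,\xi)\times\{t\}$. Suppose that a convex component of one Liouville foliation is isomorphic to a concave component of another. Then they can be glued, after multiplying the first form by a small constant and inserting a piece of the symplectization.\\

A \emph{tube} in a foliated $(2m+1)$--manifold is a neighborhood $D^{2m}\times\S^1$ of a closed transversal, foliated by the disks. Removing its interior preserves minimality and the groups $\pi_j$, $j\leq 2m-2$. In a Liouville foliation, a unitary frame along the transversal and Darboux's theorem give a thin tube on which $\lambda=\lambda_{st}+dh$ leafwise. We subtract from $\lambda$ the differential of a cut--off of $h$. The complement of the tube is then a Liouville foliation with a new concave component $(\S^{2m-1},\xi_{st})\times\S^1$.

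\subsection{A Chern number}

Let $W^{2m}$ be a connected cobordism with a stable complex structure, induced on the ends by almost contact structures $\xi_\pm$. The stable bundle has a unique representative of rank $m$ extending $\xi_\pm\oplus\C$. Denote by $\ch(W)\in\Z$ its Euler number relative to the section $1\in\C$. It is additive under composition of cobordisms, and unchanged by connected sum with a stably framed manifold.

\begin{lemma}\label{lem:chern}
We have $\ch(W)\equiv\chi(W,\partial_-W)$ modulo $2$. If $W=M\times[0,1]$ and $\ch(W)=0$, then $\xi_-$ and $\xi_+$ are homotopic. For $n$ even, it suffices that $\ch(W)$ be divisible by $2\cdot n!$.
\end{lemma}
\begin{proof}
The pair $(SO/U,\,SO(2m)/U(m))$ is $(2m-1)$--connected with $\pi_{2m}=\Z$. So there is a single integer obstruction to destabilizing the structure relative to the boundary, and it is half the difference between the relative Chern and Euler numbers; see \cite{Tho}. This gives the first two claims, because $SO(2n+1)/U(n)=SO(2m)/U(m)$. For $n$ even, twice the generator of $\pi_{2m}(BU)$ is stably trivial as a real bundle and has $c_m=\pm2\cdot n!$. We can use it to modify the stable structure in an interior ball.
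\end{proof}

\subsection{Dehn surgery}\label{ssec:dehn}

Let $(X^{2n+1},\SF,\lambda)$ be an exact symplectic foliation and $S$ a parametrized Lagrangian sphere in a leaf. Since $S$ is simply connected, $\SF$ is a product near $S$. The theorems of Moser and Weinstein give a foliated neighborhood $U\times[-\varepsilon,\varepsilon]$, with $U$ a disk bundle in $T^*\S^n$, on which $\lambda=\lambda_{can}$ after subtracting a leafwise differential. In particular, $S$ can be pushed to a Lagrangian sphere in any nearby leaf.\\

Cut $X$ along $U\times\{0\}$ and reglue with the Dehn twist $\tau$ or its inverse, as in \cite{MT}. The pull--back of $\lambda_{can}$ by $\tau^{\pm1}$ is $\lambda_{can}+dh$ with $h$ compactly supported. The forms $\lambda_{can}+\chi(t)dh$, with $\chi$ a step function, interpolate between the two sides. So the resulting manifold $X^\pm$ again has an exact symplectic foliation. We call $\pm$ the \emph{sign} of the surgery.\\

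The trace $W^\pm$ is obtained from $X\times[0,1]$ by replacing $U\times[-\varepsilon,\varepsilon]\times[0,1]$ with the standard Lefschetz fibration over a rectangle \cite[Section 1]{Se}, modelled on
\begin{equation}\label{eq:trace}
\{z_1^2+\dots+z_m^2=t\pm it'\}\subset\C^m\times\R^2(t,t').
\end{equation}
It consists of one $m$--handle attached along $S$, and $t$ defines the foliation on both ends. The tangent spaces to the leaves and to the fibres form a complex bundle of rank $n$ away from the critical point. Its sum with $\C$ extends as the trivial bundle $\C^m$ of the model. This endows $W^\pm$ with a stable complex structure. The number $\ch(W^\pm)$ is the index of the differential of the quadratic form, and the two models have opposite orientations. Hence
\begin{equation}\label{eq:signs}
\ch(W^+)=-\ch(W^-)\in\{1,-1\}.
\end{equation}

\section{h--Principles and Constructions}\label{sec:hprin}

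Subsection \ref{ssec:quoted} states the results that we quote. The remaining subsections use them to construct the ambient manifold $N$.

\subsection{The h--principles}\label{ssec:quoted}

\begin{theorem}$($\cite[Theorems A and A$'$]{Me}$)$\label{thm:Me}
Let $Q$ be a compact connected manifold of dimension at least $4$, with a Haefliger structure and a cooriented hyperplane field. Suppose that near $\partial Q$ both come from one foliation transverse to $\partial Q$. Then both are homotopic, relative to $\partial Q$, to those of a minimal foliation.
\end{theorem}

We also use that a Haefliger structure on a complex of dimension at most $2$ is homotopic to the trivial one \cite{Th}.

\begin{theorem}$($\cite[Theorems 1.1 and 1.2]{BEM}$)$\label{thm:BEM}
On a closed connected manifold, every almost contact structure is homotopic to an overtwisted contact structure. Consider two loops of contact structures, all equal on a ball to one overtwisted structure. If the loops are homotopic through almost contact structures fixed on that ball, they are homotopic through contact structures.
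\end{theorem}

\begin{theorem}$($\cite[Theorem 1.1]{EM}$)$\label{thm:EM}
Consider a connected almost symplectic cobordism of dimension at least $6$ between non--empty contact manifolds, with an overtwisted component in the concave end. It admits a Liouville structure in the same formal class inducing the given contact structures.
\end{theorem}

\begin{theorem}$($\cite[Theorem B]{BM}, with zero Lee form$)$\label{thm:BM}
Let $Q$ be a compact manifold of odd dimension at least $7$ with $\partial Q=\partial_-Q\sqcup\partial_+Q$. Consider a taut foliation all of whose leaves meet both $\partial_-Q$ and $\partial_+Q$. Every leafwise almost symplectic structure is homotopic to that of a Liouville foliation with $\partial_-Q$ concave and $\partial_+Q$ convex.
\end{theorem}

\subsection{Prescribing the convex boundary}

\begin{lemma}\label{lem:filling}
Let $Q^{2m+1}$ be compact and connected, with a minimal foliation and a leafwise almost symplectic structure. Suppose that a component of $\partial Q$ is $Y\times\S^1$, foliated by copies of $Y$. Suppose that the structure there is that of a convex boundary $(Y,\xi)\times\S^1$, with $\xi$ contact. Then the complement of two tubes close to $Y\times\S^1$ is a Liouville foliation in the given formal class, whose only convex component is $(Y,\xi)\times\S^1$.
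\end{lemma}
\begin{proof}
Remove a tube parallel to $\{pt\}\times\S^1$. By minimality, Theorem \ref{thm:BM} applies with $\partial_+Q=Y\times\S^1$. We obtain on $Y$ a loop of contact structures $\xi_t$, formally homotopic to the constant loop $\xi$. After a fibrewise isotopy, the loop and the homotopy are constant on a Darboux ball.

Let $\xi_{ot}$ be an overtwisted structure on $\S^{2m-1}$ homotopic to $\xi_{st}$. Join the Darboux ball to a compact piece of the symplectization of $\xi_{ot}$ by a Weinstein 1--handle, independently of $t$. Smoothly, this removes a second tube. The convex boundary becomes the loop $\xi_t\#\xi_{ot}$. By Theorem \ref{thm:BEM} and foliated Gray stability \cite{CPP}, it is isomorphic to $(Y,\xi\#\xi_{ot})\times\S^1$. Theorem \ref{thm:EM} gives a Liouville structure on $Y\times[0,1]$ going from $\xi\#\xi_{ot}$ to $\xi$, and we glue on its product with $\S^1$.
\end{proof}

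We shall use the following observation twice.
\begin{itemize}
\item[$(\ast)$] On a ball with two smaller balls removed, an almost complex structure given near two of the three boundary spheres, and compatible with an orientation, extends.
\end{itemize}
Indeed, this manifold retracts onto those two spheres joined by an arc.

\subsection{A concave solid torus}

There is no compact Liouville manifold with only concave boundary. The situation for foliations is different, and the following example has the homotopy type of a solid torus in low degrees.

\begin{proposition}\label{prop:sink}
There is a minimal Liouville foliation $\Sigma^{2m+1}$ with concave boundary such that $\pi_1\Sigma=\Z$ is generated by a closed transversal and $\pi_j\Sigma=0$ for $2\leq j\leq n$.
\end{proposition}
\begin{proof}
\emph{Step 1: a cobordism.} Use coordinates $(\theta,p)$ on $T^*\T^m$, where $\T^m=\R^m/\Z^m$, and regard $\{|p|\leq2\}$ as a subset of $\T^m\times\S^m$. The complement of a ball in $\T^m\times\S^m$ is parallelizable. We can choose the parallelization to extend the standard one of $\{|p|\leq2\}$, by correcting it with a map pulled back from $\T^m$.

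By $(\ast)$ and Theorems \ref{thm:BEM} and \ref{thm:EM}, the complement of $\{|p|<2\}$ and two balls is a Liouville cobordism from $S^*\T^m$ and an overtwisted sphere to $(\S^{2m-1},\xi_{st})$. Rescale it and glue it on top of $\{1\leq|p|\leq2\}$. Add a piece of symplectization so that the convex end is the boundary of a standard ball $B(R)\subset\C^m$, with its standard form. Call the result $C$. It is diffeomorphic to $\T^m\times D^m$ minus two balls. The projection $\theta$ extends to a map $\theta:C\to\T^m$, which we take to be constant near $\partial_+C$.\\

\emph{Step 2: the self--gluing.} Let $b$ be a large integer. Foliate $C\times\S^1$, with $u\in\S^1=\R/\Z$, by the fibres of
$$\Theta=b^mu+\theta_1+b\theta_2+\dots+b^{m-1}\theta_m\in\R/\Z.$$
The leaves cover $C$, and we pull back the Liouville form. Contracting $p$, dilating $\theta$ and translating gives a symplectic embedding $z\mapsto(\theta(z),p(z))$ of $B(2R)$ into $\{1<|p|<2\}\subset T^*\R^m$. Choose $b$ larger than the diameter of its $\theta$--projection. Consider the map $B(2R)\times\S^1\to C\times\S^1$ given by
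$$(z,t)\longmapsto\Big(\theta(z)+(t,0,\dots,0),\ p(z),\ -b^{-m}\sum_jb^{j-1}\theta_j(z)\Big).$$
It satisfies $\Theta=t$. It is injective, because an integer vector $v$ with $|v_j|<b$ and $\sum b^{j-1}v_j\equiv0$ modulo $b^m$ is zero. So it defines a tube. Normalize the form on this tube as in Subsection \ref{ssec:liouville}, and remove the interior of $B(R)\times\S^1$. The new concave boundary and the convex boundary $\partial_+C\times\S^1$ are both $\partial B(R)\times\S^1$, with the same leafwise form. We glue them by $u=t$, and call the resulting hypersurface the \emph{neck}.\\

\emph{Step 3: a filling.} The kernel $\T'$ of $\Theta:\T^m\times\S^1\to\S^1$ is a torus covering $\T^m$. The concave component $S^*\T^m\times\S^1$ is isomorphic to the product contact foliation $S^*\T'\times\S^1$. It bounds
$$D^*\T'\times\S^1\cong\T^m\times\S^1\times D^m,$$
which is parallelized compatibly with its leafwise complex structure. By interior framed surgeries on spheres of dimension at most $n$, we obtain a manifold $Q$ with the same boundary on which $\theta_1$ extends to an $m$--connected map $Q\to\S^1$.

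In odd dimensions, a stable complex structure comes from an almost contact structure, also relative to the boundary. The Haefliger structure of $\partial Q$ is pulled back from a circle, so it extends over $Q$. Apply Theorem \ref{thm:Me} and Lemma \ref{lem:filling} to $Q$, and glue the result along $S^*\T^m\times\S^1$. This is $\Sigma$. It has no convex boundary. It is minimal because every leaf enters $Q$.\\

\emph{Step 4: the topology.} Let $\Sigma'$ be $\Sigma$ cut along the neck. Up to removing tubes, $\Sigma'$ is $Q\cup(\T^m\times\S^1\times D^m)$, which is obtained from $Q$ by attaching cells of dimension at least $m$. Hence $\theta_1:\Sigma'\to\S^1$ is $m$--connected. It has degree $1$ and $0$ on the circle factors of the two copies of the neck $\S^{2m-1}\times\S^1$.

Homotopy pushouts preserve the connectivity of maps. So $\Sigma$ has an $m$--connected map to the mapping torus of a constant map $\S^1\to\S^1$, which is homotopy equivalent to a circle. Any loop crossing the neck once generates $\pi_1\Sigma$. Join the two copies of the neck by a leafwise path in $\Sigma'$, and close it up by a positively transverse arc in the neck. This loop can be perturbed to a closed transversal.
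\end{proof}

\subsection{The ambient manifold}

\begin{proposition}\label{prop:ambient}
Let $(M,\xi,\SH)$ be as in Theorem \ref{thm:main}. There exist a connected Liouville foliation $(N^{2m+1},\SF,\lambda)$ with concave boundary and a function $\zeta:N\to\C$, transverse to zero and non--vanishing on $\partial N$, such that:
\begin{enumerate}
\item[a.] $\zeta^{-1}(0)=M$, and the inclusion $M\subset N$ is $n$--connected.
\item[b.] $M$ is transverse to $\SF$ and the induced foliation $\SF_M$ is homotopic to $\SH$. Under the isomorphism $T\SF|_M\cong T\SF_M\oplus\C$ given by $d\zeta$, the form $d\lambda$ is homotopic to the structure $\xi\oplus\C$.
\item[c.] A dense leaf $L_0$ contains in its interior an embedded bouquet $\SB$ of loops $\ell_0,\dots,\ell_s$, with vertex $o$. Their classes generate $\pi_1N$ as a semigroup, and $\ell_0$ is null--homotopic. In some transverse coordinate at $o$, the holonomy of each $\ell_j$ is $t\mapsto t/2$.
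\end{enumerate}
\end{proposition}
\begin{proof}
Embed in $M$ a bouquet $\SB$ whose loops generate $\pi_1M$ as a semigroup, with $\ell_0$ null--homotopic. A neighborhood of $\SB$ contains a product $G\times\S^1$, where $G$ is a $2n$--dimensional thickening of $\SB$. Foliate it by the suspension that assigns to each loop one diffeomorphism of $\S^1$, equal to $t\mapsto t/2$ near a fixed point. We identify $\SB$ with its copy in the leaf of that fixed point.

Since $G\times\S^1$ retracts onto a 2--complex, both $\SH$ and the hyperplane field of $\xi$ can be homotoped to agree with this foliation there. Theorem \ref{thm:Me}, applied to the complement, gives a minimal foliation $\SF_M$ in the required homotopy classes.

Endow $M\times D^2$ with the foliation $\SF_M\times D^2$ and the structure $\xi\oplus\C$. Choose a thin, unitarily framed tube along a closed transversal in $M\times\{1/2\}$. Remove two smaller tubes from it. By $(\ast)$, we can redefine the structure inside the original tube so that one of the new boundary components is formally the convex $(\S^{2m-1},\xi_{st})\times\S^1$. Apply Lemma \ref{lem:filling} to this component. Then glue it to the complement of a tube in $\Sigma$ along the transversal of Proposition \ref{prop:sink}. This defines $N$.

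The function $\zeta$ is the $D^2$--coordinate, made equal to $1/2$ near the tubes and on $\Sigma$. The inclusion of $\S^{2m-1}\times\S^1$ in the complement of the tube in $\Sigma$ is $n$--connected, which gives (a). Both pieces of $N$ are minimal, so $L_0$ is dense. The other claims hold by construction.
\end{proof}

\section{Donaldson Hypersurfaces and Local Models}\label{sec:local}

We now cut $N$ with an approximately holomorphic section that has no zeros near the boundary. This requires a section that grows towards the concave end with bounded logarithmic derivative. To obtain it, we let the rescaled geometry become complex hyperbolic there. Constants denoted by $C$ do not depend on the parameter $k$.

\subsection{Rescaling}

For $c\in[0,c_0]$, let $H_c=\{w\in\C^m:c|w|^2<4\}$, with its complete K\"ahler metric of holomorphic curvature $-c$ that is standard at the origin. The Hermitian line bundle on $H_c$ with curvature $-i\omega$ has a holomorphic section $\sigma$ with
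$$|\sigma|=(1-c|w|^2/4)^{1/c},\qquad\text{or }\ |\sigma|=e^{-|w|^2/4}\ \text{ if }c=0.$$
If $r$ is the distance to the origin, then $|w|\leq r$ and $|\sigma|\leq Ce^{-r/\sqrt{c_0}}$. Fix $c_0>0$ so small that the following hold uniformly in $c$. Balls of radius $r$ in $H_c\times\R$ have volume $O(e^r)$. For each polynomial $P$, the section $P\sigma$ and its covariant derivatives are $O(e^{-10r})$.\\

Attach to $N$ the negative symplectization $(0,1]\times\partial N$, with $\lambda=x\alpha$. We call it the \emph{collar}, and from now on $N$ includes it. Extend $\lambda$ to an ambient form. For a large number $k$, consider the connection $\nabla=d-ik\lambda$ on the trivial line bundle. On the collar, set $y=kx$ and
$$\sqrt c=k^{-1/2}+(\sqrt{c_0}-k^{-1/2})\,\beta(\log y/\log k),$$
where $\beta$ decreases from $1$ on $(-\infty,3/4]$ to $0$ on $[7/8,\infty)$. Sets of the form $\{y\geq\mathrm{const}\}$ are understood to contain the complement of the collar.

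Fix a compatible complex structure on the leafwise contact distribution of $\partial N$, with metric $g_\xi$. Extend it by $J\partial_y=R_\alpha/(cy^2)$, where $R_\alpha$ is the leafwise Reeb field. The leafwise metric associated to $k\,d\lambda$ is
$$\frac{dy^2}{cy^2}+cy^2\alpha^2+y\,g_\xi.$$
For $y\geq k^{7/8}$, the structure $J$ does not depend on $k$, and we extend it to the rest of $N$ independently of $k$.

Finally, fix a transverse vector field, which on the collar is pulled back from $\partial N$. Declare it to be orthogonal to the leaves and of length $T_k$, for a very large constant $T_k$. All distances refer to this metric. We write $B(p,r)$ for balls in $N$ and $B_L(p,r)$ for balls in a leaf $L$.

\begin{lemma}\label{lem:charts}
For suitable $T_k$ there are radii $R_k\to\infty$ with the following property. Each $p\in\{y\geq k^{1/3}\}$ is the centre of a foliated chart, defined on the ball of radius $R_k$ in some $H_c\times\R$. In this chart, and in a suitable gauge, the differences between the metric, $J$, $\nabla$ and their product models tend to zero with all derivatives as $k\to\infty$, uniformly in $p$.
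\end{lemma}
\begin{proof}
On $\{x\geq1/2\}$ and outside the collar, the leafwise metric is $k$ times a fixed one, and the usual rescaling of Darboux charts applies with $c=0$.

Otherwise, let $y_*$ and $c_*$ be the values at $p$. Take leafwise Darboux coordinates $(z,v)\in\R\times\C^n$ on $\partial N$, in which $\alpha=dz+\vartheta$, with $\vartheta$ the standard Liouville form, and $J$ is standard at the origin. Multiply $v$ by $\sqrt{y_*}$ and $z$ by $\sqrt{c_*}\,y_*$; both factors tend to infinity. Replace $y$ by a coordinate $h$ with $dh=dy/(\sqrt c\,y)$ and $h(p)=0$. The $h$--derivatives of $\log\sqrt c$ are $O(1/\log k)$. Hence, on balls of fixed radius, the metric approaches
$$dh^2+e^{2\sqrt{c_*}h}(dz+\sqrt{c_*}\,\vartheta)^2+e^{\sqrt{c_*}h}|dv|^2,$$
and $J$ approaches the corresponding complex structure. This is $H_{c_*}$ in horospherical coordinates.

Such a ball, projected to $\partial N$ if it lies in the collar, has diameter tending to zero in a fixed metric. So the holonomy across it is asymptotically isometric. For each $k$, the dependence of all tensors on the transverse coordinate disappears as $T_k\to\infty$. The convergence of the curvature gives that of $\nabla$ in the radial gauge. A diagonal argument provides $R_k$.
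\end{proof}

\subsection{Transversality}

The operators $\partial$ and $\bar\partial$ are the leafwise ones defined by $J$ and $\nabla$. Where $c=c_0$, the formula for $J\partial_y$ gives $\bar\partial(y^{-1/c_0})=0$. Extend $\zeta$ to the collar independently of $y$, and define
$$s_0=\frac{\zeta}{|\zeta|}\,\big(y/\sqrt k\,\big)^{-1/c_0},$$
cut off to zero between $y=k^{2/3}$ and $y=2k^{2/3}$, where it tends to zero. The derivatives of $\zeta$ on the collar tend to zero in our metric. Thus, on $\{y\geq k^{1/3}\}$, the derivatives of $s_0$ are $O(|s_0|+1)$, and $\bar\partial s_0\to0$ wherever $s_0$ is bounded.

\begin{proposition}\label{prop:section}
There is $\eta>0$ such that, for large $k$, there exists a section $s=s_0+s_1$ with the following properties. The section $s_1$ and its derivatives are bounded independently of $k$, $\bar\partial s_1\to0$ uniformly, and $|s|+|\partial s|\geq\eta$ everywhere.
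\end{proposition}
\begin{proof}
We use the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. Consider finitely many events of probability at most $\mathsf p$, each independent of the collection of all but at most $\mathsf d$ others. If $e\mathsf p(\mathsf d+1)\leq1$, then with positive probability none of them occurs.

Let $\Gamma$ be a maximal $\frac12$--separated subset of $\{y\geq k^{1/3}\}$. For $p\in\Gamma$, transplant the sections $\sigma,w_1\sigma,\dots,w_m\sigma$ by the chart at $p$. Cut them off leafwise at radius $R_k/4$, and transversely between $|t|=2$ and $|t|=3$. The resulting sections $\sigma_{p,j}$ and their derivatives are $O(e^{-9r})$, and $|\bar\partial\sigma_{p,j}|\leq\varepsilon_ke^{-9r}$ with $\varepsilon_k\to0$. A ball of radius $r\leq R_k/2$ contains $O(e^r)$ points of $\Gamma$. So every sum $s_1=\sum a_{p,j}\sigma_{p,j}$ with $|a_{p,j}|\leq1$ satisfies the first two conditions. Choose the $a_{p,j}$ independently and uniformly in the unit disk.

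Fix a large number $b$ and put $\eta=e^{-3b}$. Let $s^p$ be the sum of $s_0$ and the terms of $s_1$ centred within distance $b$ of $p$. Let $E_p$ be the event that $|s^p|+|\partial s^p|\leq2\eta$ somewhere in $B(p,1)$. This event is empty unless $|s_0|\leq C$ on $B(p,1)$. In that case $(s^p,\partial s^p)$ is $C$--Lipschitz there, with $C$ independent of $b$.

At each point of $B(p,1)$, the jet $(s^p,\partial s^p)\in\C^{m+1}$ is an affine function of $(a_{p,0},\dots,a_{p,m})$, and its linear part has bounded inverse. Its norm is therefore at most $C\eta$ with probability $O(\eta^{2m+2})$. Cover $B(p,1)$ by $O(\eta^{-(2m+1)})$ balls of radius $\eta$. We obtain that $E_p$ has probability $O(e^{-3b})$.

The event $E_p$ shares variables with $O(e^{2b})$ others. For large $b$, the local lemma gives coefficients for which no $E_p$ occurs. On $B(p,1)$, the omitted terms have $C^1$--norm $O(e^{-8b})$, which is less than $\eta/2$ for large $b$. The balls $B(p,1)$ cover $\{y\geq k^{1/3}\}$, and $s_0$ dominates $s_1$ elsewhere.
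\end{proof}

Choose $\delta>0$, independent of $k$, such that $|s_0|>|s_1|+1$ for $y\leq\delta\sqrt k$. Put
$$N'=\{y\geq\delta\sqrt k\},\qquad X=s^{-1}(0).$$
Then $X$ is a closed submanifold of the interior of $N'$, and $s/\zeta$ has positive real part on $\partial N'$. Along $X$ we have $|\bar\partial s|<\eta\leq|\partial s|$ for large $k$. Hence $X$ is transverse to $\SF$, and $\lambda$ induces on $X$ an exact symplectic foliation.

\subsection{Milnor fibres}

Let $\SU$ be a subset of a leaf $L$, with a null--homotopy of its inclusion in $L$. The null--homotopy trivializes $TL|_\SU$. Thus $\nabla s$ gives a complex trivialization of $T(X\cap L)\oplus\C$ over $X\cap\SU$. Along a parametrized Lagrangian sphere, this bundle has a second trivialization, namely $(T\S^n\oplus\R)\otimes\C=\C^m$.

\begin{definition}
A parametrized Lagrangian sphere in $X\cap\SU$ is admissible if these two trivializations are homotopic.
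\end{definition}

The model is the real sphere in the quadric $\sum z_j^2=1$. The Dehn twist is the monodromy of the quadric, and the trivialization $\C^m$ is defined on the whole Lefschetz fibration. So the twist preserves it up to a homotopy relative to the boundary. Therefore \emph{twists along admissible spheres, and their inverses, take admissible spheres to admissible spheres}.

\begin{lemma}\label{lem:milnor}
For every $\rho$ there is $\rho'$ such that the following holds for large $k$. Let $p\in N'$, let $L$ be the leaf through $p$, and put $D=X\cap L$. There is a compact domain $F\subset D\cap B_L(p,\rho')$ such that:
\begin{enumerate}
\item[a.] $F$ is diffeomorphic to the Milnor fibre of $w_1^d+\dots+w_m^d$ for some $d\geq5$, and a distinguished basis of $H_n(F)$ is represented by admissible Lagrangian spheres in $F$.
\item[b.] The inclusions $D\cap B_L(p,\rho)\subset D\cap B_L(p,\rho')$ and $X\cap B(p,\rho)\subset X\cap B(p,\rho')$ are homotopic to maps into $F$.
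\end{enumerate}
\end{lemma}
\begin{proof}
Along $X$, the derivative $\nabla s$ is bounded and $|\partial s|\geq\eta$. So the field $\partial_t$ of the chart at $p$ lifts to a bounded vector field tangent to $X$. Its flow pushes $X\cap B(p,\rho)$ into $D\cap B_L(p,C\rho)$. It thus suffices to prove the leafwise statement.

Suppose that it fails for some $\rho$, along a sequence with $k\to\infty$, $\rho'\to\infty$ and centres $p_k\in N'$. After passing to a subsequence, the sections converge on the central plaques to a holomorphic section $f\sigma$ on some $H_c$, with $|f\sigma|+|\nabla(f\sigma)|\geq\eta$. We construct $F$ within a bounded distance of $p_k$ for all large $k$, which is a contradiction.\\

\emph{A local deformation.} Choose Euclidean balls $B_1\Subset B_2\Subset B_3\Subset H_c$ centred at the origin, with $B_1$ containing the metric ball of radius $\rho+1$. Approximate $f$ on $B_3$ by a generic polynomial $P$ of degree $d\geq5$. Its top--degree part has an isolated singularity, and $Z=P^{-1}(0)\subset\C^m$ is smooth. For large $a_0$, the set $F_0=Z\cap a_0\overline{B}_2$ is a Milnor fibre of $\sum w_j^d$.

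Since $|dP|$ is bounded below at infinity, symplectic parallel transport for $P$ is defined away from the critical values. So a distinguished basis of $H_n(Z)$ is represented by Lagrangian vanishing cycles for the flat form \cite{AGV,Se}. They are admissible, by transport to the quadric model. We take $a_0$ so large that they lie in $F_0$.

Consider the path of holomorphic functions that goes linearly from $f$ to $P$, and then through $P(aw)$, $1\leq a\leq a_1$, where $a_1\gg a_0$. Along this path, $f^{-1}(0)\cap\overline B_1$ is carried by an isotopy inside $B_2$ into $F_0/a_1$. The K\"ahler form of $H_c$ on $F_0/a_1$, rescaled, tends to the flat form on $F_0$ as $a_1\to\infty$. Lagrangian spheres persist under small exact perturbations of the form. We fix $a_1$ so that the spheres persist in $F_0/a_1$. All these properties survive a small perturbation of the path on $B_3$.\\

\emph{A global deformation.} By Taylor expansion, approximate the path on $B_3$ by $f+P_\tau$, $\tau\in[0,1]$. Here $P_0=0$, and the $P_\tau$ belong to the space $\mathcal P$ of polynomials of some bounded degree, which contains the affine functions. The pairs $(P',w)\in\mathcal P\times H_c$ such that $f+P'$ has a singular zero at $w$ form a complex manifold of dimension $\dim\mathcal P-1$. So after a generic perturbation of the path, every $f+P_\tau$ is transverse to zero on $H_c$.

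The sections $P_\tau\sigma$ decay at infinity. Therefore, for large $R$, we may cut them off between radii $R$ and $2R$, and the zero sets remain smooth and symplectic. Add these cut--off sections to $s|_L$. For large $k$ we obtain an isotopy of symplectic hypersurfaces $D_\tau\subset L$, with $D_0=D$, which is constant outside $B_L(p_k,2R+1)$.

The forms are exact, so Moser's argument gives symplectomorphisms $D\to D_\tau$ that are the identity outside that ball. The stable trivializations vary continuously with $\tau$. The hypersurface $D_1$ contains a small perturbation of $F_0/a_1$, and we let $F$ be its preimage in $D$. It satisfies (a) and (b).
\end{proof}

Put $\pi=\pi_1N$, and let $\widetilde X\subset\widetilde N$ be the preimage of $X$ in the universal cover.

\begin{corollary}\label{cor:lefschetz}
For large $k$, the pair $(N,X)$ is $n$--connected. There is $\rho_0$, independent of $k$, such that the group
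$$K=\pi_{n+1}(N,X)=H_{n+1}(\widetilde N,\widetilde X)$$
is generated by classes supported in lifts of balls $B(p,\rho_0)$ with $p\in N'$.
\end{corollary}
\begin{proof}
Balls of bounded radius are contractible, and $F$ is non--empty and $(n-1)$--connected. So for $j\leq n$, a $j$--cell in $B(p,\rho)$ with boundary in $X$ can be pushed into $X$ within $B(p,\rho')$, relative to its boundary.

Take a relative cycle or a relative disk, retract it into $N'$, and triangulate it finely. Push its $n$--skeleton into $X$, one dimension at a time. This uses Lemma \ref{lem:milnor} for $n+1$ successive radii. It proves that the pair is $n$--connected, and hence the equality defining $K$, by Hurewicz's theorem. Each $(n+1)$--simplex has become a relative cycle in a ball of bounded radius.
\end{proof}

\section{Lagrangian Spheres}\label{sec:spheres}

In this section we represent the elements of $K$ by Lagrangian spheres. We assemble the Milnor fibres of Lemma \ref{lem:milnor} along a tree in a single leaf. The holonomy of $\SB$ lets such a tree reach every deck translate in $\widetilde N$.

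\subsection{Vanishing lattices}

Let $\Lambda$ be a free abelian group of finite rank with a $(-1)^n$--symmetric form and a given basis. For $n$ even, put $\epsilon=(-1)^{n/2}$, assume that the basis vectors have square $2\epsilon$, and set $q(v)=\epsilon\la v,v\ra/2\in\Z$. For $n$ odd, put $\epsilon=1$, and let $q:\Lambda\to\Z/2$ be the quadratic refinement of the form that equals $1$ on the basis. In both cases
$$q(v+v')=q(v)+q(v')+\epsilon\la v,v'\ra.$$
Let $\Delta$ be the set of images of the basis vectors and their negatives under the group generated by the Picard--Lefschetz transformations of the basis. Two elements of $\Delta$ with pairing $\pm1$ lie in the same orbit.

\begin{theorem}$($\cite{Eb,Ja}; see also \cite{Be} and \cite[Theorem 33]{Eb2}$)$\label{thm:lattice}
Suppose that $\Delta$ is a single orbit. Suppose also that part of the basis has the intersection matrix of a distinguished basis of $w_1^d+\dots+w_m^d$, with $d\geq5$. Then
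$$\Delta=\{v\in\Lambda:\ q(v)=1,\ \la v,\Lambda\ra=\Z\}.$$
\end{theorem}

The cited results require a vanishing sublattice $A_2\oplus U\oplus U$ for $n$ even, where $U$ is the hyperbolic plane, and one of type $E_6$ for $n$ odd. These are present because $\sum w_j^d$ is adjacent to the stabilizations of $U_{12}$ and $E_6$. They also show that the Milnor lattice of $\sum w_j^d$ contains vectors $e,e'$ with
\begin{equation}\label{eq:hyp}
q(e)=q(e')=0,\qquad\la e,e'\ra=1.
\end{equation}
The vanishing cycles of this Milnor lattice form a single orbit \cite{AGV}, and each of them has pairing $1$ with another one.

\subsection{Trees}

Let $T$ be a finite tree in $L\cap N'$, for a leaf $L$. Denote by $\SU_r$ its $r$--neighborhood in $L$, and put $V_r=X\cap\SU_r$. Lemma \ref{lem:stairs} below provides a function $\varphi$, independent of $k$. Given a constant $r_*$, we say that $T$ is \emph{good} if any two points of $T$ at distance $r\leq r_*$ in $L$ are joined in $T$ by a path of length at most $\varphi(r)$.\\

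For a good tree, and $r_*$ large compared with $r$, there is $r'$, independent of $T$ and $k$, such that:
\begin{itemize}
\item[-] $\SU_r$ is null--homotopic in $\SU_{r'}$;
\item[-] $V_r$ lies in one component of $V_{r'}$, and its loops contract there.
\end{itemize}
Indeed, triangulate $\SU_r$ finely and send each vertex to a nearest point of $T$. Extend this map over each simplex within the subtree spanned by its vertices. It moves points a bounded distance, so it is homotopic to the inclusion along geodesics. This proves the first claim. For the second, take a path or a disk given by the first claim, and push it into $X\cap L$ as in Corollary \ref{cor:lefschetz}.

We shall need only a bounded number of these enlargements. We fix $r_*$ accordingly, and then fix $k$. We write $\SU$ and $V$ for the neighborhoods, and treat $\SU$ as contractible and $V$ as simply connected, with the understanding that homotopies take place in the next larger neighborhood.

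In particular, admissibility is defined for spheres in $V$. The holonomy of $V$ is trivial, so it has a foliated neighborhood $V\times(-\varepsilon,\varepsilon)\subset X$. Once a lift of $T$ to $\widetilde N$ is chosen, each $n$--sphere in $V$, together with its null--homotopy in $\SU$, defines a class in $K$.\\

Call the spheres given by Lemma \ref{lem:milnor} at a point $p$ the \emph{small system} if $\rho=\rho_0+1$. They lie in a leafwise ball of some radius $\rho_1$. Call them the \emph{large system} if $\rho=\rho_1+2$. Mark finitely many points of $T$, including its vertices, so that consecutive ones are at distance at most $1$. We take $\SU$ large enough to contain the small and large systems at all marked points.

Let $\Lambda$ be the free abelian group on these spheres, with the intersection form pulled back from $X\cap L$. There are homomorphisms from $\Lambda$ to $\pi_n(V)$ and to $K$.

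\begin{proposition}\label{prop:roots}
For a good tree, every $v\in\Lambda$ with $q(v)=1$ and $\la v,\Lambda\ra=\Z$ is represented in $\pi_n(V)$ by an admissible Lagrangian sphere.
\end{proposition}
\begin{proof}
We first check that $\Delta$ is a single orbit. Each system lies in one orbit. Let $p$ and $p'$ be equal or consecutive marked points, and let $F$ be the Milnor fibre of the large system at $p$. Take a sphere $S$ of the small system at $p'$, and a class in the span of that system pairing to $1$ with $S$. By Lemma \ref{lem:milnor}(b), they are homologous to classes $x,x'\in H_n(F)$ with $\la x,x'\ra=1$.

If $q(x)=1$ in $H_n(F)$, which is automatic for $n$ even, then $x$ is a vanishing cycle of $F$ by Theorem \ref{thm:lattice}. It then pairs to $1$ with another vanishing cycle. Otherwise $n$ is odd and $q(x)=0$. Then one of $x'$ and $x'+x$ has $q=1$, and it is a vanishing cycle by the same theorem. In both cases $S$ pairs to $1$ with an element in the orbit of the large system at $p$. Since $T$ is connected, there is only one orbit.

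By Theorem \ref{thm:lattice}, the vector $v$ is the image of a basis vector under a word in the Picard--Lefschetz transformations. Apply the same word in Dehn twists to the corresponding sphere. The result is an admissible Lagrangian sphere. A twist along $S$ changes the homotopy class of a sphere by one signed copy of $S$ for each intersection point. Since $V$ is simply connected, the new sphere represents $v$.
\end{proof}

\subsection{Staircases}\label{ssec:stairs}

Fix a small $t>0$, and let $o_i$ be the point at height $2^{-i}t$ on the transversal through $o$. By Proposition \ref{prop:ambient}(c), a word in the letters $\ell_0,\dots,\ell_s$ lifts to a leafwise path through $o_0,o_1,o_2,\dots$. We call this path the \emph{spine}. Every element of $\pi$ is represented by arbitrarily long words.

Given finitely many points $p_a\in L_0\cap N'$, choose shortest paths $\gamma_a$ in $L_0\cap N'$ from $\SB$ to $p_a$. For small $t$, the path $\gamma_a$ lifts to a nearby leafwise path, called a \emph{tail}. It can be attached to any step of the spine that uses the loop on which $\gamma_a$ starts. A \emph{staircase} is a spine with one tail for each $a$. We lift it to $\widetilde N$ starting near a fixed lift of $o$.

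\begin{lemma}\label{lem:stairs}
There is a function $\varphi$, independent of $k$, for which the following holds. If $t$ is small and the tails are attached at sufficiently distant steps, then the staircase is a good tree. It remains good if the spine is prolonged.
\end{lemma}
\begin{proof}
For small $t$, the staircase lies in a thin transverse neighborhood of a compact domain of $L_0$. Points of it at leafwise distance $r\leq r_*$ project to points of $L_0$ at distance at most $r+1$.

Near $\SB$ the leafwise metric is $k$ times a fixed one, and we may assume that the edges of $\SB$ meet at non--zero angles. So points of $\SB$ at distance $r$ are joined in $\SB$ by a path of length $O(r)$. The heights of the $o_i$ are distinct, so this gives the condition for two points of the spine.

Two points of $L_0\cap N'$ at distance $r$ are joined within $N'$ by a leafwise path of length bounded in terms of $r$: push a geodesic into $N'$ along $\partial_y$. Since $\gamma_a$ is a shortest path, this gives the condition for two points of one tail. It also shows that a point of a tail close to the spine is close to the start of that tail, which reduces this case to the first one.

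Finally, the holonomy along the finitely many paths $\gamma_a$ changes heights by a bounded factor, which may depend on $k$. The heights of the steps decrease geometrically. So tails attached at sufficiently distant steps never pass through a common plaque of radius $r_*$.
\end{proof}

Fix the small system at $o$ and vectors $e,e'$ in its span satisfying \eqref{eq:hyp}. For small $t$, push this system to the plaques of the $o_i$, and use these copies as the small systems there. They lie within distance $\rho_1+1$ of $o_i$, which suffices for Proposition \ref{prop:roots}. Denote the copies of $e,e'$ by $e_i,e_i'\in\Lambda$. Copies at different $o_i$ are disjoint, hence orthogonal. If the spine from $o_i$ to $o_j$ represents $1\in\pi$, then $e_i-e_j$ and $e_i'-e_j'$ vanish in $K$.

\begin{proposition}\label{prop:classes}
Given $\kappa_1,\dots,\kappa_r\in K$, there are a good staircase and vectors $v_i\in\Lambda$ mapping to $\kappa_i$, such that $q(v_i)=1$ and $\la v_i,\Lambda\ra=\Z$.
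\end{proposition}
\begin{proof}
By Corollary \ref{cor:lefschetz}, each $\kappa_i$ is a finite sum of classes supported in balls of radius $\rho_0$ in $\widetilde N$. Since $L_0$ is dense, the projection of each centre is within distance $1/2$ of a point $p_a\in L_0\cap N'$. Choose the word so that the lift of each tail ends within distance $1$ of the corresponding centre in $\widetilde N$. By Lemma \ref{lem:milnor}(b), the class in that ball lies in the span of the small system at the end of the tail. Hence $\kappa_i$ is the image of some $x_i\in\Lambda$.

Prolong the spine with the letter $\ell_0$, to points $o_a,o_b,o_c$ far from the supports of the $x_i$. Put
$$v_i=x_i+(e_a-e_b)+n_i(e_a'-e_c').$$
Then $v_i$ maps to $\kappa_i$ and $\la v_i,e_a'-e_c'\ra=1$. Also $q(v_i)=q(x_i)+\epsilon n_i$, which equals $1$ for a suitable integer $n_i$.
\end{proof}

\section{Proof of the h--Principle}\label{sec:proof}

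\subsection{Preliminaries}

A \emph{normal map} on a manifold $Z$ is a map $f:Z\to N$ together with a stable isomorphism between $TZ$ and $f^*T\SF$. It induces on $Z$ a stable complex structure and a Haefliger structure. The inclusions of $X$ and $M$ are normal maps, by means of $\nabla s$ and $d\zeta$. On $X$ they induce the structures of its symplectic foliation. On $M$ they induce those of $\xi$ and $\SH$, by Proposition \ref{prop:ambient}(b).

A \emph{surgery link} is a framed link of $n$--spheres in $X$, with an extension of the normal map of $X$ to its trace. We fix lifts of the components to $\widetilde X$. The cores of the handles then define classes in $K$.

\begin{lemma}\label{lem:bordism}
There is a surgery link whose trace $W$ is a normal cobordism from $X$ to $M$.
\end{lemma}
\begin{proof}
The functions $s$ and $\zeta$ on $N'$ are joined by a homotopy with no zeros on $\partial N'$. The zero set of a generic such homotopy is a normal cobordism $W^{2m}$ from $X$ to $M$. By interior surgeries, make $W\to N$ an $m$--connected map \cite[Theorem 1.2]{Wa}. Both $X\to N$ and $M\to N$ are $n$--connected, so the pairs $(W,X)$ and $(W,M)$ are $n$--connected.

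By duality, $H_*(\widetilde W,\widetilde X)$ is concentrated in degree $m$ and is stably free over $\Z[\pi]$ \cite[Lemma 2.3]{Wa}. After connected sums with the standard framed $\S^m\times\S^m$, it has a basis for which the Whitehead torsion vanishes. Represent this basis by disks $(D^m,\S^n)\to(W,X)$. They can be made disjoint and embedded by piping their double points across the boundary, because $\pi_1X=\pi_1W$. Their neighborhoods are handles on a collar of $X$. The complement is an $s$--cobordism of dimension at least $6$, hence a product.
\end{proof}

Each further summand $\S^m\times\S^m$ adds to the link a Hopf pair contained in a ball, and does not change $\ch(W)$.\\

We next compare two surgery links with traces $W$ and $W'$ and the same classes in $K$. For each $i$, choose a homotopy of maps of pairs $(D^m,\S^n)\to(N,X)$ between the $i$--th cores. The two cores and the homotopy of their boundaries form an $m$--sphere $A_i$ in
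$$(-W)\cup(X\times[0,1])\cup W',$$
together with a null--homotopy in $N$. By \cite[Theorem 1.1]{Wa}, this determines a regular homotopy class of framed immersions. By Hirsch's theorem, we may take the immersion to be standard in the two handles and to lie in $X\times[0,1]$ otherwise. We obtain the intersection and self--intersection numbers of \cite[Chapter 5]{Wa}:
$$I(A_i,A_j)=\sum_{g\in\pi}(\widetilde A_i\cdot g\widetilde A_j)\,g\in\Z[\pi],\qquad\mu(A_i)\in\Z[\pi]/\big(g-(-1)^mg^{-1}\big).$$
They have the following standard properties.
\begin{itemize}
\item[-] They are additive under concatenation of homotopies.
\item[-] For $i\neq j$, the number $I(A_i,A_j)$ can be computed from any generic representatives of the homotopies. So can $\mu(A_i)$, up to an integer multiple of $1\in\pi$.
\item[-] For $n$ odd, $I(A_i,A_i)=\mu(A_i)+\overline{\mu(A_i)}$, and this determines $\mu(A_i)$.
\end{itemize}

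\begin{lemma}\label{lem:compare}
If all $\mu(A_i)$ and all $I(A_i,A_j)$, $i<j$, vanish, then $W$ and $W'$ are diffeomorphic relative to $X$. The diffeomorphism identifies their normal maps up to homotopy.
\end{lemma}
\begin{proof}
The Whitney trick in $X\times[0,1]$, of dimension at least $6$, makes the $A_i$ disjoint and embedded. This gives a framed concordance between the links. The codimension is $m\geq3$, so by \cite{Hu} the concordance is isotopic to the trace of an isotopy. This identifies $W$ with $W'$. The difference between the two normal maps on the $i$--th handle is the normal map of the framed sphere $A_i$. It is trivial by the choice of the framed immersion.
\end{proof}

Dehn surgery along an admissible sphere in $V\times\{t_i\}$ defines a surgery link. Indeed, map the model \eqref{eq:trace} into $\SU\times(-\varepsilon,\varepsilon)$, using the null--homotopy of $\SU$ and preserving the coordinate $t$. Admissibility says that the complex bundle isomorphism extends over the handle. The normal map so obtained induces on $X^\pm$ its own foliation and its own stable complex structure.

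\begin{lemma}\label{lem:flip}
For $n$ even, reversing the sign of the Dehn surgery on the $i$--th component changes $\mu(A_i)$ by $1$. It does not change the other invariants.
\end{lemma}
\begin{proof}
Use the same null--homotopy and trivialization for both signs. In $(-W^-)\cup W^+$, the two models \eqref{eq:trace} form a Lefschetz fibration with two equal vanishing cycles. This is the quadric $\sum z_j^2=w^2-1$ with its standard stable framing, and the two cores form its vanishing sphere. For $m$ odd, the Kervaire form takes the value $1$ on this sphere \cite{Le}. The change takes place in a small neighborhood of the component, so it affects nothing else.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the signs.} Take $W$ from Lemma \ref{lem:bordism}. Add at least $2\cdot n!$ further summands $\S^m\times\S^m$, and enough of them that the number $r$ of handles is at least $|\ch(W)|$. By Lemma \ref{lem:chern}, $\ch(W)\equiv r$ modulo $2$. By \eqref{eq:signs}, we can choose $r$ signs so that the trace $W'$ of $r$ Dehn surgeries with these signs has $\ch(W')=\ch(W)$.\\

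\emph{Step 2: a Lagrangian link.} Let $\kappa_i\in K$ be the classes of the handles of $W$. Propositions \ref{prop:classes} and \ref{prop:roots} give a staircase, vectors $v_i$, and admissible Lagrangian spheres in $V$ representing them. Push the $i$--th sphere to $V\times\{t_i\}$, where $t_1<\dots<t_r$ are small. With the chosen signs, these spheres form a surgery link with classes $\kappa_i$. Compare it with the link of $W$. This gives invariants $I(A_i,A_j)$ and $\mu(A_i)$, which we must cancel.\\

\emph{Step 3: the linking.} Suppose that we wish to add a term $\pm g$ to $I(A_i,A_j)$, with $i<j$, or to $\mu(A_i)$, in which case we put $j=i$. Prolong the spine through points $o_a,o_b,o_c,o_d$, with $a<b<c<d$. Choose the word so that the spine from $o_0$ to these points represents $g,1,g,1$ respectively. The old $V$ meets the foliation chart at $o$ in finitely many plaques. So we can take $a$ large enough that none of them has height between those of $o_d$ and $o_a$. Now
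$$\text{add }\pm(e_a-e_c)\text{ to }v_i,\qquad\text{add }e_b'-e_d'\text{ to }v_j.$$
We do this for all the required terms, using disjoint ranges of heights.

The added vectors vanish in $K$ and have $q=0$. They are orthogonal to each other, to the old $v_i$, and to the vector dual to them in Proposition \ref{prop:classes}. So Proposition \ref{prop:roots} represents the new vectors by admissible Lagrangian spheres in the new $V$. Shrink the $t_i$, preserving their order, so that they fit in the product neighborhood of the new $V$. This is an isotopy of the old link. Place the new spheres at the same heights $t_i$, and keep the same signs.

We describe a homotopy from the new link to the old one, in three stages.
\begin{itemize}
\item[1.] Inside a thin slab around $V\times\{t_i\}$, the new $i$--th sphere is homotopic to the old one joined by thin tubes to spheres representing the added classes. The slabs are disjoint and simply connected. So this creates only self--intersections, with group element $1$.
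\item[2.] The spine from $o_a$ to $o_c$ represents $1\in\pi=\pi_1X$. So the tube joining $e_a$ to $-e_c$ can be moved to a vertical segment in the chart at $o$. The same holds for $e_b'$ and $-e_d'$. The tubes follow arcs and $n+2<2n+1$, so by general position they cause no intersections, here or in the next stage.
\item[3.] Slide $e_a$ vertically down to $e_c$ and cancel the two. It crosses $e_b'$ algebraically once, with group element $g$. It meets nothing else, except for self--intersections with group element $1$. Then cancel $e_b'$ with $e_d'$, which creates only self--intersections with group element $1$.
\end{itemize}
The cores follow these moves inside $\SU$ and inside the chart at $o$, so this is a homotopy of maps of pairs. With the right choice of the sign in $\pm(e_a-e_c)$, it adds the desired term. Thus all $I(A_i,A_j)$, $i<j$, now vanish, and each $\mu(A_i)$ is an integer multiple of $1$.

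For $n$ odd this multiple is zero. To see it, compute the change in $I(A_i,A_i)$. It is the intersection number of the homotopy above with the corresponding homotopy of framed push--offs. The framed push--off of a Lagrangian sphere differs from its push--off to a nearby leaf by a number of meridians, and this number depends only on the sign of the surgery. It is the same at both ends of the homotopy, so we may use push--offs to a nearby leaf instead. The calculation above then applies to two parallel components. As $\la e,e\ra=\la e',e'\ra=0$, each term with $j=i$ contributes exactly $\pm(g+g^{-1})$. Hence $\mu(A_i)$ changes by exactly the desired amount.

For $n$ odd, therefore, all the invariants vanish and $\ch(W')=\ch(W)$.\\

\emph{Step 4: the case of even $n$.} Each $\mu(A_i)$ is now $0$ or $1$, the coefficient of $1$ being taken modulo $2$. By Lemma \ref{lem:flip}, we make them all zero by reversing some signs. This changes $\ch(W')$ by an even number, which we correct as follows.

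Consider one of the summands $\S^m\times\S^m$ from Step 1, with its standard basis $(x,x')$. The basis $(x+x',x')$ defines another handle decomposition of the same normal cobordism $W$. Since $\mu(x+x')=1$, its link is a Hopf pair that differs from the standard one only in the invariant $\mu$ of the first component. So if we reverse the sign of the corresponding Dehn surgery, all invariants vanish with respect to this new handle decomposition.

Among the summands of Step 1, at least $n!$ have the same sign on their first component. Reversing $j$ of these signs changes $\ch(W')$ by $2j$ in a fixed direction. For a suitable $j$ we obtain $\ch(W')\equiv\ch(W)$ modulo $2\cdot n!$.\\

\emph{Step 5: conclusion.} Let $X'$ be the result of the Dehn surgeries. It has an exact symplectic foliation, by Subsection \ref{ssec:dehn}. Lemma \ref{lem:compare} identifies $W'$ with $W$. Thus $X'$ is diffeomorphic to $M$, and their normal maps are homotopic. In particular, the foliation of $X'$ is homotopic to $\SH$ as a Haefliger structure.

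The homotopy of normal maps also gives a stable complex structure on $M\times[0,1]$, which joins $\xi$ to the almost contact structure of $X'$. Its Chern number is $\pm(\ch(W')-\ch(W))$. This is zero for $n$ odd, and a multiple of $2\cdot n!$ for $n$ even. By Lemma \ref{lem:chern}, the two almost contact structures are homotopic.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:class} and \ref{cor:spheres}}

A strong symplectic foliation defines an almost contact structure. Conversely, given an almost contact structure, take $(\SF,\lambda)$ from Theorem \ref{thm:main} and any closed 2--form $\Omega$ on $M$. For a large constant $C$, the form $C\,d\lambda+\Omega$ is symplectic on the leaves and is cohomologous to $\Omega$. This proves Corollary \ref{cor:class}.

Homotopy spheres are stably parallelizable, so those of odd dimension are almost contact. Theorem \ref{thm:main} then gives Corollary \ref{cor:spheres}.\hfill$\Box$

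\end{document}
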